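\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\K}{\mathsf K}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}

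\begin{document}

\title{Stable vector bundles, non-abelianization, and bipartite graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suen used non-abelianization to construct torus-equivariant vector bundles on toric surfaces, and found cluster coordinates on their moduli in rank two. We treat general, non-equivariant bundles of every rank. To each Chern character of positive rank and large discriminant on a smooth projective toric surface we attach a bipartite graph on the two-torus, with more white than black vertices, such that the general stable sheaf is the cokernel of its Kasteleyn matrix. The resulting map from rank one local systems to the moduli space is \'etale, and it identifies the Goncharov--Kenyon cluster Poisson structure with the Bottacin Poisson structure. Under a coprimality condition it is an open immersion. In particular, every moduli space of stable sheaves on $\PP^2$ with coprime rank and degree and discriminant at least $3$ contains a dense cluster torus.
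\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective toric surface over $\C$ with character lattice $M$, and put $T^2=M_\R/M$. Mirror symmetry, in the form of the coherent--constructible correspondence \cite{FLTZ,Kuw}, matches coherent sheaves on $X$ with Lagrangian branes in $T^*T^2$, and equivariant sheaves with branes in $T^*M_\R$. An embedded exact Lagrangian $L$ carries a torus $H^1(L,\C^\times)$ of local systems. If the general member of a moduli space of sheaves is mirror to such a brane, then the moduli space should have a dense torus chart, on which its Poisson structure is the intersection form of $L$.

Two cases of this picture have been worked out. The first concerns equivariant bundles. Building on \cite{OS}, Suen \cite{Suen} turned local systems on a Lagrangian multi-section into explicit transition functions by non-abelianization. In rank two he obtained cluster charts, and he predicted cluster structures in higher rank. Equivariant bundles, however, account only for torus-fixed points in the moduli spaces of all bundles.

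The second case concerns sheaves of rank zero. The Kasteleyn matrix of a minimal bipartite graph on $T^2$ is square, and its cokernel is a line bundle on a spectral curve \cite{KO,GK}. This spectral transform is birational \cite{Fock,GGK}, and it is the mirror functor applied to an embedded exact Lagrangian attached to the graph \cite{STWZ,TWZ}. George and Inchiostro \cite{GI} matched the two Poisson structures in the case of $\PP^2$.

The aim of this paper is to treat the classical moduli spaces, those of stable sheaves of arbitrary positive rank. Let $\xi\in K(X)$ have rank $r\ge1$, first Chern class $c$ and Euler characteristic $\chi$. Let $\cM(X,\xi)$ be the moduli space of simple torsion-free sheaves of class $\xi$. It is smooth, and it contains the stable sheaves for any polarization as an open subset. The invariant bivector field of $X$ gives it a Poisson structure \cite{Bot}. Put $g=\gcd(r,c\cdot K_X)$. Listing the boundary curves $D_1,D_2,\dots$ in cyclic order, consider the condition
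\begin{equation}\tag{$*$}
\text{the numbers } c\cdot(D_1+\dots+D_i) \text{ represent all classes in } \Z/g .
\end{equation}
It holds if $g=1$, and on $\PP^2$ it holds if rank and degree are coprime.

For a bipartite graph $\Gamma\subset T^2$, the torus $\TT_\Gamma=H^1(\Gamma,\C^\times)$ carries the cluster Poisson structure of \cite{GK}. Its Casimirs are the holonomies along the zig-zag paths $C$. With suitable signs, we denote them by $Z=(Z_C)$. Let $\TT^\circ_\Gamma$ be all of $\TT_\Gamma$ if $(*)$ holds, and otherwise the dense open set where the $Z_C$ are distinct.

\begin{theorem}[=Theorem \ref{thm:main}]\label{thm:A}
Suppose that $c$ is nef and $\chi\le0$. There are a connected bipartite graph $\Gamma\subset T^2$, with $g$ zig-zag paths and $r$ more white than black vertices, and a flat family $(E_\kappa)_{\kappa\in\TT_\Gamma}$ of torsion-free sheaves of class $\xi$ on $X$, extending the cokernels of the Kasteleyn matrices, with the following properties.
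\begin{enumerate}
\item $\Ext^*(E_\kappa,E_{\kappa'})\cong H^*(\Gamma,\kappa^{-1}\kappa')$, provided that $(*)$ holds or that $Z_C(\kappa)\ne Z_{C'}(\kappa')$ for all $C\ne C'$.
\item The map $\Psi:\TT_\Gamma^\circ\to\cM(X,\xi)$, $\kappa\mapsto E_\kappa$, is \'etale and Poisson, and it is injective on each symplectic leaf.
\item If $(*)$ holds, then $\Psi$ is an open immersion of the whole torus.
\end{enumerate}
\end{theorem}

The graph $\Gamma$ is a deformation retract of an embedded exact Lagrangian $L_\Gamma\subset T^*T^2$ \cite{STWZ}. Part (1) is thus the comparison of Ext groups with Floer cohomology that mirror symmetry predicts. The hypotheses hold after a twist by a line bundle once the discriminant $\Delta=\frac12(c/r)^2-\mathrm{ch}_2/r$ is large, and the chart is then dense.

\begin{theorem}[=Theorem \ref{thm:dense}]
There is a constant $\Delta_X$ such that, for every $\xi$ of positive rank with $\Delta(\xi)\ge\Delta_X$, Theorem \ref{thm:A} applies to a twist of $\xi$ and $\Psi$ has dense image. Hence, for any polarization, the general stable sheaf of class $\xi$ is a twisted Kasteleyn cokernel. One may take $\Delta_{\PP^2}=3$.
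\end{theorem}

\begin{corollary}[=Corollary \ref{cor:P2}]
If $r$ and $c_1$ are coprime and $\Delta\ge3$, then the smooth projective moduli space $M_{\PP^2}(r,c_1,c_2)$ contains the cluster Poisson torus $\TT_\Gamma$ as a dense open Poisson subvariety.
\end{corollary}

When the auxiliary real parameters of the construction vary, the chart changes by cluster mutations (Proposition \ref{prop:mutation}).

The main difficulty is to find the graph. The class $\xi$ determines a multivalued piecewise linear function, which we view as a locally convex polygonal curve on $T^2$. We let this curve expand as a wavefront. It sweeps out an arrangement of surfaces in $T^2\times\R$, whose chambers are labelled by Euler characteristics of modifications of our sheaves along the boundary. The graph is the locus where the chambers labelled $-1$ and $+1$ touch. Its vertices define line bundles with real coefficients. Since no point of the graph lies in the strict future of another, the only morphisms between these line bundles are those given by the edges. The theorem is deduced from this vanishing.

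Several ingredients have precedents. The balanced degree sequences that we use along the boundary are familiar from the classification of simple bundles on cycles of lines \cite{BDG}. Plabic graphs arise as levels of zonotopal tilings in \cite{Gal} and as higher order Voronoi diagrams in \cite{BMM}. Matchings indexed by the cones of a fan appear in \cite{GK}, and our real coefficients play the role of the toric stacks of \cite{TWZ}. Cluster structures on the related $K$-theoretic Coulomb branches are constructed in \cite{SS}. Rationality in the coprime case on $\PP^2$ was known \cite{Sch}. What is new is the chart, with its homological and Poisson properties.

We do not reach all stable characters: on $\PP^2$, for instance, part of the region between the Dr\'ezet--Le Potier curve \cite{DLP} and $\Delta=3$ remains open. As in \cite{GK,Suen}, cluster structures are meant birationally, and we do not describe the complement of the charts. We make no claim about the equivariant moduli spaces of \cite{Suen}. Mirror symmetry is not used in the proofs, and we do not prove that $\Psi$ agrees with the mirror functor.

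\subsection*{Organization}
Section \ref{sec:objects} fixes notation. We construct the wavefront in Section \ref{sec:slice}, the graph in Section \ref{sec:graph} and the sheaves in Section \ref{sec:nonab}. Theorem \ref{thm:A} is proved in Section \ref{sec:main}. Section \ref{sec:app} contains examples and the remaining results.

\section{Vector bundles via bipartite graphs and non-abelianization}

\subsection{The objects}\label{sec:objects}

We will work on a smooth toric blow-up $Y$ of $X$, chosen in Lemma \ref{lem:slice}. Let $\rho_i$, $i\in\Z/n$, be its primitive ray generators in counterclockwise order. Let $\sigma_i$ be the cone spanned by $\rho_i,\rho_{i+1}$, let $U_i$ be its affine chart, and let $D=\sum D_i$ be the boundary.

A \emph{real divisor} $y=\sum y_iD_i$ is identified with the function on $N_\R=\Hom(M,\R)$ that is linear on cones and has $y(\rho_i)=y_i$. Points of $M_\R$ are real divisors. Nef divisors are the convex functions. For nef $y$, the edges of the polygon $P_y=\{x\in M_\R:x\le y\}$ have lattice lengths $y\cdot D_i=y_{i-1}+D_i^2y_i+y_{i+1}$.

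Let $S^1$ be the circle of directions in $N_\R$. An \emph{arc} is a nonempty connected proper subset of $S^1$. We have \cite[\S9.1]{CLS}
\begin{equation}\label{eq:coh}
H^k(Y,\cO(\fl y))=\bigoplus_{m\in M}\widetilde H^{k-1}\big(\{\theta\in S^1:y(\theta)<m(\theta)\}\big).
\end{equation}
An empty set contributes the section $z^{-m}$, and an arc contributes nothing. In particular $\chi(\cO(\fl y))=\#(P_y\cap M)$ for nef $y$.

Identify the canonical bundle with $\cO(-D)$ by the invariant two-form. A simple torsion-free sheaf has $\Ext^2(E,E)=\Hom(E,E(-D))^*=0$, so the algebraic space $\cM(X,\xi)$ is smooth. Its Poisson tensor \cite{Bot} is the natural map
\[
\Ext^1(E,E)^*=\Ext^1(E,E(-D))\longrightarrow\Ext^1(E,E).
\]
Pulling back to $Y$ a sheaf that is locally free along the boundary changes neither its Ext groups nor this map. We use the same letters for classes on $X$ and their pullbacks.

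For a bipartite graph $\Gamma\subset T^2$, let $L_\Gamma$ be the ribbon surface obtained by reversing the cyclic order of the edges at each black vertex. Its boundary components are the \emph{zig-zag paths}. A point of $\TT_\Gamma$ is a system of edge weights $\kappa_e\in\C^\times$ up to rescaling at the vertices. The holonomies $X_\gamma$, $\gamma\in H_1(\Gamma,\Z)$, have the bracket
\[
\{X_\gamma,X_{\gamma'}\}=\langle\gamma,\gamma'\rangle X_\gamma X_{\gamma'},
\]
where $\langle\,,\rangle$ is the intersection form of $L_\Gamma$ \cite{GK}. The face holonomies are the cluster variables. The overall sign of the bracket depends on an orientation, and we do not track it.

\subsection{The multi-section and its level function}\label{sec:slice}

For the rest of this section $c$ is nef and $\chi\le0$. A \emph{side} is a pair $s=(i,j)$ with $i\in\Z/n$ and $0\le j<r$. Define its degree $d_s\ge0$ and its successor $s^+=(i+1,j^+)$ by
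\begin{equation}\label{eq:succ}
j+c\cdot D_i=r\,d_s+j^+,\qquad 0\le j^+<r .
\end{equation}
Write $s^-$ for the predecessor. The permutation $s\mapsto s^+$ has $g$ cycles, all of the same length, and $\sum_jd_{(i,j)}=c\cdot D_i$. One should picture each cycle as a closed polygonal curve on $T^2$, on which $s$ has normal $\rho_i$ and length $d_s$. This is a non-equivariant analogue of the tropical Lagrangian multi-sections of \cite{OS,Suen}.

For a real vector $u=(u_s)$ indexed by the sides, put $k_s=\fl{u_s}$ and define the \emph{lengths} and the \emph{level}
\begin{align*}
\ell_s(u)&=d_s+u_{s^-}+D_i^2u_s+u_{s^+},\\
h(u)&=\chi+\sum_{s=(i,j)}\Big(k_s(d_s+1)+\tfrac12D_i^2\,k_s(k_s+1)+k_sk_{s^+}\Big).
\end{align*}
A real divisor $y$ gives the vector $u_{(i,j)}=y_i$.

\begin{lemma}\label{lem:level}
\begin{enumerate}
\item Raising one floor from $k_s-1$ to $k_s$ increases $h$ by $\ell_s(k)+1$.
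\item For a real divisor $y$, $h(y)=\chi+c\cdot\fl y+r\big(\chi(\cO(\fl y))-1\big)$. Moreover $h(u+m)=h(u)$ for all $u$ and all $m\in M$.
\item If $u\le u'$ and all lengths of $u$ and $u'$ are nonnegative, then $h(u)\le h(u')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is immediate, and the formula in (2) is Riemann--Roch. Lengths are $M$-invariant, so by (1) the difference $h(u+m)-h(u)$ is constant. It vanishes at $u=0$.

For (3), add to both vectors the same small generic positive vector close to an ample divisor. The floors do not change. Along the segment from $u$ to $u'$ all lengths are now positive, and the coordinates cross integers one at a time. When $u_s$ does so, $h$ changes by the integer
\begin{equation}\label{eq:jump}
\ell_s(u)+1-\{u_{s^-}\}-\{u_{s^+}\}>-1,
\end{equation}
where braces denote fractional parts.
\end{proof}

\begin{definition}
Take weights $0<a_{(i,0)}<\dots<a_{(i,r-1)}<\frac12$, a real divisor $Q$, and an ample real divisor $A$ with positive coefficients. Identify $(x,t)\in M_\R\times\R$ with the real divisor $p=x+Q+tA$, and put
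\[
h^+(p)=h(p+a),\qquad h^-(p)=\lim_{\epsilon\downarrow0}h(p+a-\epsilon A).
\]
We call $(a,Q,A)$ a \emph{slice} if
\begin{enumerate}
\item[(i)] $0<\ell_s(p+a)<1$ for all $s$ and $0\le t\le1$;
\item[(ii)] $h^+\le0$ when $t=0$, and $h^-\ge0$ when $t=1$.
\end{enumerate}
It is \emph{generic} if no four of the planes $\{p_i+a_{(i,j)}=k\}$, $k\in\Z$, meet.
\end{definition}

Since $A$ is ample, the linear parts $(\rho_i,A_i)$ of the functions $p\mapsto p_i$ span the extremal rays of a strictly convex cone, in cyclic order. In particular any three are independent, so almost every $Q$ is generic. By Lemma \ref{lem:level}(3), $h^+$ is upper and $h^-$ is lower semicontinuous, jointly in $p$ and the parameters. Being a slice is therefore an open condition.

\begin{lemma}\label{lem:slice}
Some smooth toric blow-up $Y$ of $X$ admits a generic slice.
\end{lemma}

\begin{proof}
Put $\nu=c/r$ and call the rays of $X$ \emph{old}. Choose an ample rational divisor $R$ on $X$ with positive coefficients, so small that $c\cdot R<1$ and no translate of $P_R$ contains two lattice points. In the relative interior of each edge of $P_{\nu+R/2}$ choose a rational segment of lattice length $\{\nu\cdot D_i\}$, possibly a point. Let $P'$ be the convex hull of these segments. By sliding them, we can make the remaining edges of $P'$ avoid any given finite set of directions. Hence we may assume that these edges have lattice length less than $\frac14$. In the same way, choose a rational triangle $P''$ containing a very large disc about $0$, whose edges have lattice length less than $\frac14$ and have no old normal.

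Choose $Y$ so that its fan contains the normals of $P'$ and $P''$, no two old rays are adjacent, and $D_i^2<0$ for old $i$. Let $\nu'$ be the nef divisor with polygon $P'$. A small perturbation of $P''$ is the polygon of a nef divisor $B$ with $B\cdot D_i=0$ for old $i$ and $0<B\cdot D_i<\frac14$ for new $i$. Put $j_i=r-r\{\nu\cdot D_i\}$, so that $d_{(i,j)}-\fl{\nu\cdot D_i}$ is $1$ for $j\ge j_i$ and $0$ otherwise. With $H$ ample on $Y$ and $0<\epsilon\ll\beta\ll1$, set
\[
Q=\nu'-\nu+\beta B-r\epsilon D,\qquad A=B+\epsilon^2H,\qquad
a_{(i,j)}=r\epsilon+\begin{cases}\epsilon(j-j_i+\frac12)& i\text{ old},\\ \epsilon^2j& i\text{ new}.\end{cases}
\]
Writing $[\,\cdot\,]$ for an indicator function, we find
\[
\ell_{(i,j)}(p+a)=\begin{cases}[j\ge j_i]+\epsilon D_i^2\,(j-j_i+\frac12)+O(\epsilon^2)& i\text{ old},\\ (\nu'+(\beta+t)B)\cdot D_i+O(\epsilon)& i\text{ new}.\end{cases}
\]
This proves (i).

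For $t=0$ we have $p+a\le x+R$, because $\nu'\le\nu+R/2$. The integer $c\cdot\fl{x+R}$ is at most $c\cdot R<1$, and $\chi(\cO(\fl{x+R}))\le1$. Lemma \ref{lem:level} gives $h^+(p)\le h(x+R)\le\chi\le0$. For $t=1$ we have $p+a>x+B/2$, since $P''$ is large. The class of $\fl{x+B/2}$ is effective, so
\[
h^-(p)\ge\chi+r\big(\#(P_{x+B/2}\cap M)-1\big)\ge0 .
\]
Finally perturb $Q$ to make the slice generic.
\end{proof}

\subsection{The graph subordinate to a slice}\label{sec:graph}

Fix a generic slice, work in the slab $0\le t\le1$, and write $u=p+a$. By \eqref{eq:jump} and (i), $h^+$ jumps by $0$ or $1$ across a plane $u_s=k$. The jump is $1$ exactly along the \emph{facets}
\[
\{u_s=k,\ u_{s^-}\ge k^-,\ u_{s^+}\ge k^+\},\qquad k^\pm\in\Z,\quad d_s+k^-+D_i^2k+k^+=0 .
\]
We say that such a facet has \emph{normal} $\rho_i$. On it, the two nonnegative numbers $u_{s^\pm}-k^\pm$ add up to $\ell_s(u)\in(0,1)$. So facets are compact trapezoids, and distinct facets with the same normal are disjoint.

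The lateral sides of the facets are the \emph{creases} $\{u_s=k,\ u_{s^+}=k^+\}$. For $s=(i,j)$ we say that the crease has \emph{type} $\sigma_i$. Each crease bounds exactly two facets, and modulo $M$ there is one crease for each side $s$. Near any point, $h^+$ is therefore a constant plus indicator functions of closed half-spaces and closed wedges: a half-space for each facet interior through the point, and a wedge for each crease. The same formula with open sets gives $h^-$.

Define
\[
G=\{p:\ h^-(p)\le-1,\ h^+(p)\ge1\}.
\]
This set is closed and $M$-invariant, and by (ii) it lies in the open slab. By genericity there are four local models, in affine coordinates $\alpha,\beta,\gamma$ of the form $u_s-k$:
\begin{center}
\begin{tabular}{lll}
point & $h^+$ & $G$\\ \hline
inside an edge & $-1+[\alpha\ge0]+[\beta\ge0]$ & the line $\alpha=\beta=0$\\
black vertex & $-1+[\alpha\ge0]+[\beta\ge0]+[\gamma\ge0]$ & three negative half-axes\\
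white vertex & $-2+[\alpha\ge0]+[\beta\ge0]+[\gamma\ge0]$ & three positive half-axes\\
crease vertex & $-1+[\alpha,\beta\ge0]+[\gamma\ge0]$ & positive $\alpha$- and $\beta$-half-axes
\end{tabular}
\end{center}
We count crease vertices as white. Thus $G$ is a periodic graph with straight bounded edges. Adjacent vertices may have the same colour.

To the $\gamma$-half-axis at a vertex we attach the closed arc of $S^1$ that joins the normals of $\alpha$ and $\beta$ and avoids that of $\gamma$, and similarly for the other two. The three arcs tile $S^1$. At a crease vertex, the arc of the missing half-axis is the type of the crease.

The direction vector $q$ of an edge is a function on $N_\R$ that vanishes on the two normals. By convexity of the cone above, $q\le0$ on one of the two arcs between them and $q\ge0$ on the other. These inequalities are strict inside an arc, unless the arc is a single cone. Given a maximal cone $\sigma$, orient the edge along $q$ if $\sigma$ lies in the first arc, and against $q$ otherwise. The local models show that this \emph{$\sigma$-orientation} has the following properties.
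\begin{enumerate}
\item[(O1)] A half-axis at a white vertex is outgoing, and a half-axis at a black vertex is incoming, if and only if its arc contains $\sigma$.
\item[(O2)] For $\theta\in\sigma$, the function $p\mapsto p(\theta)$ is non-increasing along oriented edges. For $\theta$ interior to $\sigma$ it is strictly decreasing, except possibly on edges that run from a white to a black vertex.
\end{enumerate}
For the exception in (O2), note that if $q$ vanishes on $\sigma$, then we may choose its sign so that $q\ge0$. The edge is then oriented along $q$. It is a positive half-axis at its tail and a negative one at its head.

\begin{lemma}\label{lem:causal}
Let $p,p'\in G$ be distinct with $p'\le p$. Then they lie on a common edge, and $p'$ is not a black vertex. In particular, $p'<p$ cannot hold in every direction.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:level}(3), $h^+\ge1$ and $h^-\le-1$ on the segment from $p'$ to $p$, so this segment lies in $G$. Edges at a vertex are not parallel, so it lies in one edge. That edge has direction $p-p'\ge0$. Its lower end is therefore white, and $p'$ is not its upper end.
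\end{proof}

In particular, $(x,t)\mapsto x$ embeds $G/M$ in $T^2$.

White vertices have at most one outgoing edge, so a cycle in $G/M$ without black vertices would be directed for every $\sigma$. But any two edges at a white vertex are both incoming for some $\sigma$. Hence there is no such cycle, and removing the black vertices cuts $G$ into finite trees $T_w^\circ$. An open edge between two black vertices is one of them. Let $T_w$ be $T^\circ_w$ with its black leaves restored.

For each $\sigma$, the tree $T_w$ flows to a unique sink. The sink is either a crease vertex of type $\sigma$ or a black leaf whose arc contains $\sigma$. By (O2), the sublevel sets of $p\mapsto p(\theta)$ on $T_w$ are connected, and
\[
y_w(\theta)=\min_{p\in T_w}p(\theta)
\]
is linear on each cone. So $y_w$ is a real divisor. For a black vertex $b$, let $y_b$ be its position, and put $T_b=T_b^\circ=\{y_b\}$.

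Let $\widetilde\Gamma$ be the bipartite graph whose black vertices are those of $G$ and whose white vertices are the trees, and put $\Gamma=\widetilde\Gamma/M\subset T^2$. An edge $e=(b,w)$ is a half-axis at $b$. Call its arc $I_e$. For $\sigma\subset I_e$ the sink of $T_w$ is this leaf, while for $\theta\notin I_e$ the function $p(\theta)$ strictly decreases as we leave $b$ along $e$. Hence
\begin{equation}\label{eq:tight}
y_b\ge y_w,\quad\text{with equality exactly on } I_e .
\end{equation}
In particular $\widetilde\Gamma$ has no double edges, and $T_w$ is embedded in $G$.

The arcs $I_e$ at a vertex of $\Gamma$ have disjoint interiors, and their cyclic order is that of the edges on $T^2$. Indeed, at a trivalent vertex of $G$ the $t$-direction is a positive combination of the three positive half-axes, so their projections surround the vertex in the order of their arcs. This order passes to the leaves of $T_w$, because the arc of a leaf lies in the arc of every half-axis pointing towards it.

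\begin{lemma}\label{lem:match}
Put $\Pi_i=\{e:\sigma_i\subset I_e\}$.
\begin{enumerate}
\item $\Pi_i$ is a matching that covers all black vertices. The unmatched white vertices of $\Gamma$ are indexed by the $r$ sides $s=(i,j)$. They have lifts $w_s$ with $y_{w_s}(\rho_i)=-a_s$ and $y_{w_s}(\rho_{i+1})=-a_{s^+}$.
\item The symmetric difference of $\Pi_{i-1}$ and $\Pi_i$ consists of disjoint finite paths. These are the translates of paths, possibly of length zero, from $w_{s^-}$ to $w_s+m_s$ for $s=(i,j)$, where $m_s(\rho_i)=0$ and $m_s(\rho_{i+1})=-d_s$.
\item Concatenating these paths along the cycles $C$ of $s\mapsto s^+$ gives the zig-zag paths of $\Gamma$. The graph $\Gamma$ is connected and its faces are discs.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By (O1) and the uniqueness of sinks, $\Pi_i$ is a matching that covers the black vertices. The unmatched trees are those containing a crease vertex of type $\sigma_i$. Along a crease, $h^+$ increases in unit steps from a value $\le0$ to a value $\ge1$. So each crease contains exactly one point of $G$. Take for $w_s$ the tree that meets the crease $u_s=u_{s^+}=0$.

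(2) The $\sigma_{i-1}$- and $\sigma_i$-orientations differ exactly on the edges that lie in facets $F$ with normal $\rho_i$. By the local models, $G\cap F$ is a compact one-manifold whose boundary consists of the vertices on the two creases of $F$. At each of its other vertices, the two edges in $F$ have arcs meeting at $\rho_i$, so one is incoming and one is outgoing. By (O2), $G\cap F$ has no closed component. It is therefore a path between the two creases. Its image in $\widetilde\Gamma$ is a component of the symmetric difference, and all components arise in this way. The facet with $k^-=k=0$ has $k^+=-d_s$, which gives $m_s$.

(3) The concatenated path turns to the preceding edge at each black vertex and to the following edge at each white vertex, so it is a zig-zag path. Each corner at a black vertex is used exactly once, so each zig-zag path occurs once.

Every vertex of $G$ has an incoming edge. Following such edges backwards gives an infinite path on which $p(\theta)$ is non-decreasing for $\theta\in\sigma$, and unbounded for $\theta$ interior to $\sigma$. Suppose that the stabilizer in $M$ of a component of $G$ is annihilated by some $\theta\ne0$, and choose $\sigma\ni\theta$. Then $p(\theta)$ attains a maximum on this component, and it is constant on a backward path from that point. So $\theta$ lies on a ray, and the path stays in one compact facet. This is absurd. Hence each component of $G/M$ carries a rank two subgroup of $H_1(T^2)$. Two such components would intersect, and the complement of one consists of discs.
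\end{proof}

The next proposition is the key property of the graph.

\begin{proposition}\label{prop:arc}
Let $v\ne v'$ be vertices of $\widetilde\Gamma$. Then $\{\theta:y_v(\theta)<y_{v'}(\theta)\}$ is an arc, unless $v$ is black and adjacent to $v'$, in which case it is empty.
\end{proposition}

\begin{proof}
We use the following observation twice. Let $T$ be a tree, possibly with leaves removed, and let $W\subset T\times S^1$ be open or compact. Suppose that the fibres of $W$ over $T$ are arcs and that its nonempty fibres over $S^1$ are connected. Then the image of $W$ in $S^1$ is an arc. Indeed, since $T$ is simply connected, the angle lifts to a continuous function $W\to\R$, which is constant on the fibres over $S^1$. Its image is an open or compact interval that maps bijectively onto the image of $W$, so the latter is not the whole circle.

The exceptional case is \eqref{eq:tight}. In all other cases $T_v^\circ\cap T_{v'}=\emptyset$. Let $p\in T^\circ_v$ and $p'\in T_{v'}$. By Lemma \ref{lem:causal}, $p'\le p$ would force $p\in T_{v'}$, and $p<p'$ cannot hold everywhere. So $\{p'\le p\}$ is a nonempty proper subset of $S^1$. It is the intersection of the boundary of a convex polygon with a half-plane, hence an arc.

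Now fix $p$ and let $p'$ vary over $T_{v'}$. Sublevel sets in $T_{v'}$ are connected, so the observation shows that $\{y_{v'}\le p\}$ is a closed arc. Its complement $\{p<y_{v'}\}$ is an open arc. Letting $p$ vary over $T_v^\circ$, a second application shows that $\{y_v<y_{v'}\}$ is an arc.
\end{proof}

\subsection{Non-abelianization}\label{sec:nonab}

Fix edge weights $\kappa$ on $\Gamma$. Introduce symbols $f_v$ for the vertices of $\widetilde\Gamma$, with $f_{v+m}=z^{-m}f_v$. The \emph{Kasteleyn matrix} is the $\C[M]$-linear map
\[
\K f_b=\sum_{e=(b,w)}\kappa_ef_w .
\]
We absorb the usual Kasteleyn signs into $\kappa$. For a real divisor $y$, the line bundle $\cO(\fl{y-y_v})f_v$ depends only on the image of $v$ in $\Gamma$. By \eqref{eq:tight}, $\K$ defines a complex on $Y$,
\[
P(y)=\Big[\bigoplus_{b\in\Gamma}\cO(\fl{y-y_b})f_b\xrightarrow{\ \K\ }\bigoplus_{w\in\Gamma}\cO(\fl{y-y_w})f_w\Big].
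\]
Let $E(y)$ be its cokernel, and put $E=E_\kappa=E(0)$.

Call a locally defined matrix \emph{filtered} if its entry from $f_v$ to $f_{v'}$ is a section of $\cO(\fl{y_v-y_{v'}})$. Filtered matrices are closed under composition, and they act on all the $P(y)$ at once. We write $f_s=f_{w_s}$.

\begin{lemma}\label{lem:frame}
On a neighbourhood $\Omega_i$ of $D\cap U_i$ in $U_i$, the complex $P$ is filtered isomorphic to the direct sum of an identity map and the $r$ summands spanned by the $f_s$, $s=(i,j)$. In particular these $f_s$ form a frame of $E$ on $\Omega_i$. On the open orbit of $D_i$,
\begin{equation}\label{eq:trans}
f_{s^-}\equiv\zeta_s\,z^{-m_s}f_s\pmod{f_{(i,j')},\ j'>j},
\end{equation}
where $\zeta_s$ is, up to sign, the alternating product of the weights on the path in Lemma \ref{lem:match}(2).
\end{lemma}

\begin{proof}
Let $\K_i$ be the square block of $\K$ on the vertices matched by $\Pi_i$, with lifts chosen so that matched vertices are adjacent. Expand $\det\K_i$ over the perfect matchings of these vertices. The order of a term along $D_i$ is the sum of $(y_b-y_w)(\rho_i)\ge0$ over its edges. It is zero only if all these edges lie in $\Pi_{i-1}\cup\Pi_i$. That union has no cycles, so the matching is then $\Pi_i$. The same holds along $D_{i+1}$. Hence $\det\K_i$ is regular on $U_i$ and is a nonzero constant on $D\cap U_i$. By Cramer's rule, $\K_i^{-1}$ is filtered wherever the determinant is nonzero. This gives the splitting.

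The change of frame is filtered, so along $D_i$ it is triangular for the order of the weights $a_s$. Each black vertex on the path gives a relation $\kappa_ef_w+\kappa_{e'}f_{w'}+\kappa_{e''}f_{w''}=0$. Here $w,w'$ lie on the path and $y_{w''}(\rho_i)<-a_s$. The last term therefore restricts on $D_i$ to a combination of the $f_{(i,j')}$ with $j'>j$. Chaining these relations gives \eqref{eq:trans}.
\end{proof}

As in \cite{Suen}, the transition matrices are thus abelian parallel transports times monomials, with triangular corrections along the boundary. The bundle $E|_{D_i}$ has a full flag of subbundles $\cF^j_i=\langle f_{(i,j')}:j'\ge j\rangle$, whose graded pieces are the $\cO(d_s)$. For a cycle $C$ put $Z_C=\prod_{s\in C}\zeta_s$. Up to sign, this is the holonomy along the corresponding zig-zag path. The only relation among the boundary classes of the connected surface $L_\Gamma$ is that their sum is zero. So $Z_C/Z_{C'}$ is non-constant for $C\neq C'$.

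\begin{proposition}\label{prop:class}
The $E_\kappa$ are the pullbacks of a flat family of torsion-free sheaves of class $\xi$ on $X$, locally free along the boundary.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:frame}, $\K$ is injective and $E$ is locally free of rank $r$ along $D$. Injectivity for every $\kappa$ gives flatness. The singular set of $E$ is complete and lies in the dense torus, so it is finite. Since $E$ has projective dimension at most one, it is torsion-free.

We have $c_1(E)\cdot D_i=\sum_jd_{(i,j)}=c\cdot D_i$, so $c_1(E)=c$. On a curve contracted by $Y\to X$ all the $d_s$ vanish, and so $E$ is trivial there. Hence $E$ descends through each blow-down, by a pushforward that has no higher direct images and commutes with base change.

Finally, as $y_i$ increases, $E(y)$ changes only when some $y_i+a_s$ reaches an integer. By Lemma \ref{lem:frame} it then grows by a line bundle on $D_i$ of degree $\ell_s(\fl{y+a})$. By Lemma \ref{lem:level}(1), $\chi(E(y))-h(y+a)$ is independent of $y$. At a black vertex $y=y_b$, formula \eqref{eq:coh} and Proposition \ref{prop:arc} give $\chi(E(y_b))=3-1=2$, and the local model gives $h(y_b+a)=2$. Therefore $\chi(E)=h(a)=\chi$.
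\end{proof}

\subsection{The main theorem}\label{sec:main}

Let $\kappa'$ be a second system of weights, with complex $P'$ and sheaf $E'$. The complex $\cE=\cH om^\bullet(P(0),P'(0))$ computes $\Ext^*(E,E')$. Let $\cA\subset\cE$ be the subcomplex of filtered matrices.

\begin{proposition}\label{prop:ext}
We have $\mathbb H^*(\cA)=H^*(\Gamma,\kappa^{-1}\kappa')$. If $(*)$ holds, or if $Z_C(\kappa)\neq Z_{C'}(\kappa')$ for all $C\ne C'$, then $\mathbb H^*(\cA)\to\mathbb H^*(\cE)$ is an isomorphism.
\end{proposition}

\begin{proof}
The terms of $\cA$ are sums of line bundles $\cO(\fl{y_v-y_{v'}})$. By \eqref{eq:coh} and Proposition \ref{prop:arc}, they have no higher cohomology. Their sections are the identity of each vertex, in degree $0$, and one monomial for each edge, in degree $1$. The differential sends $(\phi_v)$ to $(\kappa'_e\phi_b-\phi_w\kappa_e)$. This is the twisted cochain complex of $\Gamma$.

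For $0\le k<r$, let $\cH_k\subset\cH om(E,E')$ consist of the maps that send $\cF^j_i$ into $\cF'^{\,j-k}_i$ for all $i,j$. The complexes $\cA$ and $\cE$ agree off $D$. By Lemma \ref{lem:frame}, near $D$ they are resolutions of $\cH_0$ and $\cH_{r-1}=\cH om(E,E')$. We must show that $\cQ=\cH_{r-1}/\cH_0$ is acyclic, and we do so for each $\cH_k/\cH_{k-1}$.

Consider pairs of sides $s=(i,j)$, $s'=(i,j')$ with $j-j'=k$. By \eqref{eq:succ} there are two possibilities. Either $d_s=d_{s'}$ and the pair $(s^+,s'^+)$ again has difference $k$, or $d_s=d_{s'}+1$ and that pair has difference $k-r<0$. Likewise, the preceding pair has difference $k$ or $k-r$. Call a maximal sequence of successive pairs of difference $k$ a \emph{run}.

In the frames on $\Omega_i$, the entry of a section of $\cH_k$ from $f_s$ to $f'_{s'}$ must vanish on $D_i$ if $(s,s')$ has difference greater than $k$. It must vanish on $D_{i+1}$ if $(s^+,s'^+)$ has difference greater than $k$. No pair of difference $k$ is adjacent to a pair of larger difference, and changes of frame act on $\cH_k/\cH_{k-1}$ through the diagonal terms \eqref{eq:trans}. So $\cH_k/\cH_{k-1}$ is a direct sum over the runs. Each summand is the pushforward of a line bundle on a chain or a cycle of projective lines, with one component of degree $d_{s'}-d_s$ for each pair in the run.

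On a chain the degrees are $(0,\dots,0,-1)$, so the line bundle is acyclic. On a cycle all degrees are zero, and $s,s'$ traverse cycles $C,C'$ once. These cycles are distinct: where $j$ is least on $C$, the index $j-k$ is smaller still. The holonomy of the line bundle is $(Z_{C'}(\kappa')/Z_C(\kappa))^{\pm1}$, and it is acyclic if this is not $1$. Finally, such a $C$ contains no side $(i,0)$, whereas under $(*)$ every cycle contains one. So under $(*)$ all runs are chains.
\end{proof}

For $\kappa=\kappa'\in\TT^\circ_\Gamma$ it follows that $E_\kappa$ is simple. Moreover, the isomorphism $H^1(\Gamma,\C)\to\Ext^1(E,E)$ sends a variation of the weights to the class of $\delta\K$, so it is the Kodaira--Spencer map. Thus $\Psi$ is defined and \'etale on $\TT_\Gamma^\circ$.

\begin{proposition}\label{prop:poisson}
The map $\Psi$ is Poisson.
\end{proposition}

\begin{proof}
Blow up all torus-fixed points of $Y$ and pull back the divisors $y_v$. Since $a_s+a_{s^+}<1$, Lemma \ref{lem:frame} shows that the new complex $P(0)$ resolves the pullback of $E$. The first part of Proposition \ref{prop:ext} is unchanged, and $\mathbb H^1(\cA)\to\mathbb H^1(\cE)$ is still the Kodaira--Spencer isomorphism. We may now choose a ray $\theta_e$ in the interior of each $I_e$.

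Let $\cA_<\subset\cA$ be the complex of \emph{strictly filtered} matrices, with entries in $\cO(\lceil y_v-y_{v'}\rceil-D)$. The trace pairing makes it the Serre dual of $\cA$. In the chain
\[
\cE(-D)\subset\cA_<\subset\cA\subset\cE
\]
the first inclusion is dual to the last. The Poisson tensor is therefore $\mathbb H^1(\cA_<)\to\mathbb H^1(\cA)$.

We compute cohomology with the cellular \v Cech complex of the fan. It has sections over the charts of the maximal cones in degree $0$, over the charts of the rays in degree $1$, and over the dense torus in degree $2$. Its differential $d$ first takes jumps across rays and then sums over rays. The trace on $H^2(\cO(-D))$ is the constant term. On \v Cech degree $k$, the total differential is $d+(-1)^k[\K,\cdot\,]$.

Write $\K=\sum_e\K_e$. For $e=(b,w)$, let $\K_e^*$ be the elementary matrix from $w$ to $b$ with the inverse entry. Let $\gamma=(n_e)$ be a cycle, with edges oriented from black to white, so that $\sum_{e\ni v}n_e=0$ for each vertex $v$. Choose numbers $\alpha_v(\sigma)$, indexed by maximal cones, that jump by $n_e$ across $\theta_e$ for each $e\ni v$ and are otherwise constant. For $e=(b,w)$, the difference
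\[
\delta_e=\alpha_w(\sigma)-\alpha_b(\sigma)
\]
is the same for all $\sigma$ meeting $I_e$, because the two jumps at $\theta_e$ cancel.

Let $\eta$ be the cochain of $\cA$ of total degree $0$ that has $\operatorname{diag}(\alpha_v(\sigma))$ on the cone $\sigma$, and a summand $n_e\K_e^*$ on the ray $\theta_e$ for each $e$. The latter is filtered there by \eqref{eq:tight}. Let $\omega$ be the sum of the global section $\sum_e\delta_e\K_e$ and the coboundary of $\eta$. Its components are as follows.
\begin{itemize}
\item On a cone $\sigma$ it is $\sum_e(\delta_e+\alpha_b(\sigma)-\alpha_w(\sigma))\K_e$. The coefficient of $\K_e$ vanishes if $\sigma$ meets $I_e$, and otherwise $\K_e$ is strictly filtered on the chart of $\sigma$.
\item On a ray $\theta$ the diagonal terms cancel. What remains is
\[
-\sum_{e:\,\theta_e=\theta}n_e\sum_{e'\neq e}(\K_{e'}\K_e^*+\K_e^*\K_{e'}).
\]
Only edges $e'$ adjacent to $e$ contribute, and for these $\theta_e\notin I_{e'}$. So this term is strictly filtered.
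\item On the dense torus it is $\sum_en_e\K_e^*$.
\end{itemize}
Thus $\omega$ is a cocycle of $\cA_<$. Its pairing with a tangent vector $\sum\delta'_e\K_e$ is, up to a universal sign, the constant term of $\operatorname{tr}\big((\sum\delta'_e\K_e)(\sum n_e\K^*_e)\big)$, which is $\sum n_e\delta'_e$. So $\omega$ represents $d\log X_\gamma$, and its image in $\mathbb H^1(\cA)$ is $\sum\delta_e\K_e$.

For a second cycle $\gamma'=(n'_e)$ we obtain $\{\log X_\gamma,\log X_{\gamma'}\}=\sum_en'_e\delta_e$. Compute $\delta_e$ by averaging over the two cones adjacent to $\theta_e$. The result is
\[
\sum_v\operatorname{sgn}(v)\cdot\frac12\sum_{\substack{e,e'\ni v\\ e<e'}}(n_en'_{e'}-n_{e'}n'_e),
\]
where $\operatorname{sgn}(v)$ is $1$ for white and $-1$ for black $v$, and $<$ is any linear order that induces the cyclic order at $v$. This is the intersection number of $\gamma$ and $\gamma'$ on $L_\Gamma$, counted one vertex at a time.
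\end{proof}

\begin{theorem}\label{thm:main}
If $c$ is nef and $\chi\le0$, then the graph $\Gamma$ and the sheaves $E_\kappa$ have all the properties stated in Theorem \ref{thm:A}.
\end{theorem}

\begin{proof}
By Lemmas \ref{lem:slice} and \ref{lem:match} and Propositions \ref{prop:class}, \ref{prop:ext} and \ref{prop:poisson}, only injectivity remains. Let $\kappa,\kappa'\in\TT^\circ_\Gamma$ satisfy $E_\kappa\cong E_{\kappa'}$. If they lie on the same symplectic leaf, then $Z(\kappa)=Z(\kappa')$. In that case, or if $(*)$ holds, Proposition \ref{prop:ext} gives $H^0(\Gamma,\kappa^{-1}\kappa')\ne0$. Hence $\kappa=\kappa'$. An injective \'etale map is an open immersion.
\end{proof}

\section{Examples and applications}\label{sec:app}

\subsection{Examples}

Put $d=\dim\cM(X,\xi)=r^2(2\Delta-1)+1$. Theorem \ref{thm:main} gives $b_1(\Gamma)=d$. Black vertices are trivalent, so $\Gamma$ has $d+r-1$ black vertices, $d+2r-1$ white vertices and $d-1$ faces. The Lagrangian $L_\Gamma$ has $g$ ends and genus $(d-g+1)/2$.

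\begin{example}
Let $r=1$, $c=0$ and $\chi=1-k$ with $k\ge1$. Then $\cM(X,\xi)$ is the Hilbert scheme of $k$ points, and $h^+(p)=\#(P_{p+a}\cap M)-k$. So $G$ is the order $k$ Voronoi diagram of the lattice $M$ with respect to an expanding convex polygon. For $k=1$ it is a honeycomb. The Kasteleyn matrix then has size $3\times2$, and it presents the ideal of a point of the dense torus by three binomials.
\end{example}

\begin{example}
Let $c=0$ and $c_2\ge r$. Then $g=r$, each $E_\kappa$ is trivial on every $D_i$, and by \eqref{eq:trans} the $Z_C$ are the eigenvalues of its monodromy around the cycle $D$. A stable bundle on $\PP^2$ with $c=0$ and $r\geq2$ has $\chi=r-c_2\le0$. By Lemma \ref{lem:irr} below, the construction therefore reaches the general member of every moduli space of $SU(r)$ instantons on $\PP^2$. For $r=c_2=2$ the matrix has size $8\times6$, and $L_\Gamma$ has genus two and two ends.
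\end{example}

\subsection{Applications}

To see that the chart is dense, we use prioritary sheaves. Let $F$ be a line if $X=\PP^2$, and a fibre of a ruling $X\to\PP^1$ otherwise. A torsion-free sheaf is \emph{prioritary} if $\Ext^2(E,E(-F))=0$. For a fixed class of rank at least two, the stack of prioritary sheaves is irreducible, and its general member is locally free \cite{HL,Wal}. The next lemma follows from this by a standard argument; compare \cite{DLP,CH}.

\begin{lemma}\label{lem:irr}
If $X=\PP^2$, or if $\Delta(\xi)$ exceeds a constant depending only on $X$, then $\cM(X,\xi)$ is empty or irreducible.
\end{lemma}

\begin{proof}
For $r=1$ this space is a Hilbert scheme. On $\PP^2$, simple sheaves are prioritary by Serre duality. Otherwise choose an ample $H=\sum H_iD_i$ on $X$ with $H_i\ge0$ and $H\cdot(K_X+F)<0$. Slope semistable sheaves are then prioritary. So it suffices to show that a general member $E$ of any component is slope semistable.

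Since $E$ is simple, $\Ext^2(E,E(-D_i))=0$, and deformations of $E$ surject onto those of $E|_{D_i}$. Hence $E|_{D_i}$ is a sum of line bundles whose degrees differ by at most one. It follows that the slopes of the Harder--Narasimhan factors $E_1,\dots,E_l$ differ by at most $2\sum H_i$.

Suppose that $l\ge2$. Since $H\cdot K_X<0$, we have $\Ext^2(E_k,E_j)=0$ for $j\le k$. In terms of the filtered Ext groups of \cite[\S1]{DLP}, this gives $\Ext^2_-(E,E)=0$, so $\Ext^1(E,E)\to\Ext^1_+(E,E)$ is onto. That map is zero, because the filtration of the general sheaf $E$ deforms with it. Hence $\sum_{j<k}\chi(E_j,E_k)\ge0$.

Let $E_j$ have rank $r_j$ and discriminant $\Delta_j$. By Bogomolov's inequality $\Delta_j\ge0$. Put $\delta_{jk}=c_1(E_j)/r_j-c_1(E_k)/r_k$. Since $\delta_{jk}\cdot H$ is bounded, the Hodge index theorem bounds both $\delta_{jk}^2$ and $1+\frac14\delta_{jk}^2+\frac12\delta_{jk}\cdot K_X$ above by a constant $C_0>0$ that depends only on $X$ and $H$. Riemann--Roch gives
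\[
\sum_{j<k}r_jr_k\big(\Delta_j+\Delta_k-\tfrac14\delta_{jk}^2\big)\le C_0\sum_{j<k}r_jr_k .
\]
The last sum is at most $r^2/2$, and at most $r(r-r_j)$ for each $j$. Hence $-\sum r_jr_k\delta^2_{jk}\le2C_0r^2$ and $\sum r_j\Delta_j\le2C_0r$. Therefore
\[
\Delta(\xi)=\frac1r\sum_jr_j\Delta_j-\frac1{2r^2}\sum_{j<k}r_jr_k\delta_{jk}^2\le3C_0 .\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:dense}
There is a constant $\Delta_X$, with $\Delta_{\PP^2}=3$, such that every class $\xi$ of positive rank with $\Delta(\xi)\ge\Delta_X$ has a twist to which Theorem \ref{thm:main} applies and for which $\Psi$ has dense image. The function field of $\TT_\Gamma$ is then the finite extension of that of $\cM(X,\xi)$ generated by the Casimirs $Z_C$. Under $(*)$ the two fields are equal.
\end{theorem}

\begin{proof}
Twisting preserves $\Delta$ and moves $\nu=c/r$ into a fixed bounded subset of the nef cone. There
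\[
\chi/r=1+\tfrac12\nu\cdot(\nu-K_X)-\Delta,
\]
which is non-positive for large $\Delta$. On $\PP^2$ we take $0\le\nu<1$, and $\Delta\ge3$ suffices. The image of the \'etale map $\Psi$ is open, hence dense by Lemma \ref{lem:irr}. The statements about function fields follow from the injectivity of $(\Psi,Z)$, and from that of $\Psi$ under $(*)$.
\end{proof}

\begin{corollary}\label{cor:P2}
On $\PP^2$, suppose that $r$ and $c_1$ are coprime and that $\Delta\ge3$. Then every $E_\kappa$ is stable, and $\Psi$ embeds $\TT_\Gamma$ as a dense open Poisson subvariety of $M_{\PP^2}(r,c_1,c_2)$.
\end{corollary}

\begin{proof}
Condition $(*)$ holds, so by coprimality it remains to prove slope semistability. Near $D$, let $\cH_<\subset\cH_0$ be the ideal of endomorphisms that act as zero on the graded pieces of all the flags. In the chain
\[
\cE nd(E)(-D)\subset\cH_<\subset\cH_0\subset\cE nd(E),
\]
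the last quotient is the acyclic sheaf $\cQ$, and the first is its Serre dual. So $\End(E|_D)=H^0(\cH_0/\cH_<)$. This algebra embeds in a product of copies of $\C$, and so has no nonzero nilpotents. It is the same on $Y$ and on $\PP^2$.

On $\PP^2$, let $E_1\subset E$ be a saturated subsheaf of larger slope, with quotient $E_2$. The sequence $0\to E_1|_D\to E|_D\to E_2|_D\to0$ is exact, and
\[
\chi(E_2|_D,E_1|_D)=\big(r_2c_1(E_1)-r_1c_1(E_2)\big)\cdot D>0 .
\]
These restrictions are perfect on $D$, so by Serre duality only $\Hom$ and $\Ext^1$ contribute. Hence there is a nonzero map $E_2|_D\to E_1|_D$. It gives a nonzero nilpotent endomorphism of $E|_D$, which is a contradiction.
\end{proof}

We end by comparing the charts of different slices. The next statement is the counterpart of the mutation formula for spectral networks in \cite{Suen}.

\begin{proposition}\label{prop:mutation}
If two generic slices on $Y$ are joined by a path of slices, then their graphs are related by square moves and by contractions and insertions of bivalent vertices. The two maps $\Psi$ differ by the corresponding composition of cluster mutations.
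\end{proposition}

\begin{proof}
Perturb the path so that, within the slab, five planes never meet and four planes meet only at finitely many times. Between these times $G$ moves by an isotopy. At one of these times it changes only in small balls about the quadruple points.

If two of the four planes form a crease, then $G$ has at most one trivalent vertex in the ball, and only its bivalent vertices change. The same holds if one of the planes carries no facet. If there are four separate facets, then $G$ is one of the three levels of an arrangement of four planes whose normals are in convex position. As in \cite{Gal,BMM}, the two outer levels change by flipping an edge between vertices of the same colour, and the middle level changes by a square move.

Attach to each edge of $G$ the generator $f_w$ of its tree. The part of $G$ in a ball imposes linear relations on the generators of the edges leaving the ball, and it expresses the inner generators in terms of them. A flip preserves these relations when all holonomies are kept fixed. A square expresses two opposite generators in terms of the other two by a $2\times2$ matrix of weights, and the square move replaces this matrix by its inverse. On holonomies this is the cluster mutation at the square \cite{GK}. So the sheaves before and after the change agree on the dense torus.

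We have $E=E(\lambda D)$ for $0\le\lambda\le\frac12$. For any such $\lambda$, the stalk of $E$ at the generic point of $D_i$ is generated by those $f_w$ for which $T_w$ contains a point with $p_i\le\lambda$. Take two nearby slices on the path. Each generator with $p_i\le0$ for one of them is a linear combination of generators with $p_i\le\frac12$ for the other. Hence the two sheaves agree in codimension one. Both are locally free along $D$, so they are equal.
\end{proof}

\end{document}
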